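\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Sp}{\mathrm{Sp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title{On the affinoidness of the Hodge-Tate period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Shimura variety of Hodge type at infinite level, we show that every
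affinoid in the period domain has affinoid perfectoid preimage, and that ample
line bundles pulled back from the period domain have no higher cohomology.
It follows that compactly supported completed cohomology is computed by global
perfectoid cusp forms of bounded weight.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a completed algebraic closure of $\Q_p$, with valuation ring $\co_C$
and maximal ideal $\mathfrak m$. An $\co_C$-module is \emph{almost zero} if it is
killed by $\mathfrak m$.

\subsection{The Hodge-Tate period map}

Let $\Fl$ be the adic space over $C$ parametrizing Lagrangian subspaces of the
standard symplectic space $\Q_p^{2g}$. Its Pl\"ucker coordinates
$s_I\in H^0(\Fl,\co(1))$ are indexed by the $g$-element subsets
$I\subset\{1,\dots,2g\}$. We reserve the letter $J$ for the $2^g$ subsets that
contain exactly one of $i$ and $g+i$ for every $i\le g$. The polydiscs
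\[
\Fl_J=\{\,|s_I|\le |s_J| \text{ for all } I\,\}
\]
cover $\Fl$.

Let $G\subset\Sp_{2g}$ be a group of Hodge type, as in \cite[\S 4.1]{S15}, and fix
a tame level $K^p$ inside a principal congruence subgroup of $\Sp_{2g}$ of level
at least $3$ and prime to $p$. For $K_p\subset G(\Q_p)$ compact open, let
$X_{K_p}$ be the projective compactification of the Shimura variety of level
$K_pK^p$ used in \emph{loc.~cit.} It is the minimal compactification in the
Siegel case, and is the Shimura variety itself when that is compact.

\begin{bigtheorem}[Scholze {\cite[Theorem 4.1.1]{S15}}]\label{thm:scholze}
There is a perfectoid space $X\sim\varprojlim X_{K_p}$ over $C$, and a
$G(\Q_p)$-equivariant map
\[
\pi:X\to\Fl
\]
such that each $\pi^{-1}(\Fl_J)$ is affinoid perfectoid. The boundary of $X$ is
strongly Zariski closed in each $\pi^{-1}(\Fl_J)$, and $\omega=\pi^*\co(1)$ is the
Hodge line bundle.
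\end{bigtheorem}

One often summarizes this by calling $\pi$ affinoid. What has been proved,
however, is that $\Fl$ has a \emph{basis} of affinoids with affinoid perfectoid
preimage. This is the form in which Hansen-Johansson \cite{HJ} extend the theorem
to varieties of pre-abelian type, and in which it is used by Pan \cite{Pan} and
Boxer-Pilloni \cite{BP}. Unlike affineness for morphisms of schemes, such a
property does not pass formally to all affinoids; see Remark \ref{rem:hartogs}.
As far as we know, it has remained open whether every affinoid has affinoid
perfectoid preimage, even for the modular curve.

There is a parallel question about $\omega$. Scholze \cite[\S 4.3]{S15} and
Pilloni-Stroh \cite{PS} use Theorem \ref{thm:scholze} to build formal models of
$X_{K_p}$ on which $\omega$, or a power of it, is ample. Serre's theorem then kills
higher cohomology in large weight, but the weight depends on $K_p$, and nothing
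follows about $X$. Bhatt \cite{Bhatt} proves vanishing for an ample line bundle on
a projective $p$-adic model after passing to the limit over \emph{all} finite
covers. One would like to know whether the congruence covers are enough.

We answer both questions affirmatively.

\subsection{Affinoids and ample line bundles}

Fix a closed subvariety $F\subset\Fl$ through which $\pi$ factors. One may always
take $F=\Fl$. For a compact Shimura variety one may also take the flag variety of
$G$, by Caraiani-Scholze \cite{CS}.

\begin{bigtheorem}\label{thm:affinoid}
For every affinoid open $U\subset F$, the space $\pi^{-1}(U)$ is affinoid
perfectoid.
\end{bigtheorem}

For example, a linear form in the $s_I$ with $\Q_p$-linearly independent
coefficients has no zero on the compact set $\Fl(\Q_p)$, which therefore lies in
an affinoid. Hence all of $\pi^{-1}(\Fl(\Q_p))$ lies in one affinoid perfectoid
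open. No $\Sp_{2g}(\Q_p)$-translate of a polydisc $\Fl_J$ is large enough to show
this.

Write $\omega^+=\sum_I s_I\co_X^+\subset\omega$, and let $\cI^+\subset\co_X^+$ be
the ideal of functions vanishing on the boundary.

\begin{bigtheorem}\label{thm:vanishing}
Let $i>0$ and $k>0$ be integers.
\begin{enumerate}
\item
Let $L$ be the pullback to $X$ of an ample line bundle on $F$ generated by global
sections $t_0,\dots,t_N$, and put $L^+=\sum_j t_j\co_X^+$. Then
$H^i(X,(L^+)^{k})$ is almost zero. In particular $H^i(X,L^k)=0$.
\item
The module $H^i(X,(\omega^+)^k\otimes\cI^+)$ is almost zero.
\end{enumerate}
\end{bigtheorem}

The condition $k>0$ is sharp, as in weight zero one finds the completed
cohomology
\[
\widetilde H^i_c(\Z/p^n\Z)=\varinjlim_{K_p}
H^i_c(X_{K_p}\smallsetminus\text{boundary},\,\Z/p^n\Z).
\]
In fact the positive weights compute it. Let
\[
S_k=H^0(X,(\omega^+)^k\otimes\cI^+)
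\]
be the module of integral perfectoid cusp forms of weight $k$, and let $\Lambda$
be the $\Z_p$-span of the $s_I$, of rank $r$ say. Multiplication by the $s_I$
defines a Koszul complex
\[
\mathcal S=\Big[\ \Lambda^\vee\otimes S_1\to
\textstyle\bigwedge^2\Lambda^\vee\otimes S_2\to\cdots\to
\bigwedge^r\Lambda^\vee\otimes S_r\ \Big],
\]
whose first term we place in degree $0$.

\begin{bigtheorem}\label{thm:koszul}
For all $i\ge0$ and $n\ge 1$ there is an isomorphism of almost $\co_C$-modules
\[
\widetilde H^i_c(\Z/p^n\Z)\otimes_{\Z_p}\co_C\cong H^i(\mathcal S/p^n\mathcal S).
\]
For the modular curve, this gives an almost exact sequence
\[
0\to (S_1/p^n)^{\oplus 2}\to S_2/p^n\to
\widetilde H^1_c(\Z/p^n\Z)\otimes_{\Z_p}\co_C\to0 .
\]
\end{bigtheorem}

All three theorems come from Proposition \ref{prop:lowering}. If one multiplies
the generators of $L^+$ by a small power of $p$ one at a time, then each step
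changes the sheaf only inside one affinoid perfectoid open, while all the steps
together multiply it by a scalar. This forces the higher cohomology to be almost
$p$-divisible, and hence almost zero. The argument is similar in spirit to the
bumping method of Andreotti-Grauert \cite{AG}.

\begin{remark}\label{rem:hartogs}
It is essential that the polydiscs $\Fl_J$ can be enlarged. Let $Y$ be the subset
$\max\{|x|,|y|\}=1$ of the perfectoid unit bidisc, mapping to $\mathbb P^1$ by
$[x:y]$. The two standard discs have affinoid perfectoid preimages. The disc
$|px|\le|y|$ does not, because all functions on its preimage extend to the larger
set $|x|\le1$, $|p|\le|y|\le1$. Moreover, $\co(1)$ pulls back to $\co_Y$, and
$x^{-1}y^{-1}$ defines a nonzero class in $H^1(Y,\co_Y)$.
\end{remark}

\begin{remark}
Scholze also shows that functions of finite level are dense in the functions on
$\pi^{-1}(\Fl_J)$. We do not prove this for a general $\pi^{-1}(U)$, and we do not
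claim that classical forms are dense in $S_k$.
\end{remark}

\subsection{Notation and conventions}

The prime $p$ is arbitrary. We fix a multiplicative system of powers $p^a\in C$,
for $a\in\Q$. Adic spaces are over $\Spa(C,\co_C)$, sheaf cohomology is taken in
the analytic topology, and the empty space counts as affinoid perfectoid.
Valuations of rank one are normalized to extend the absolute value of $C$.

On a perfectoid space, $\co^\circ$ is the sheaf of functions of absolute value at
most $1$ at all points of rank one. Thus
$\mathfrak m\co^\circ\subset\co^+\subset\co^\circ$. We freely use
\cite[Theorem 6.3]{S12}: if $Y$ is affinoid perfectoid then so are its rational
subsets, and $H^i(Y,\co^+)$ is almost zero for $i>0$. A sheaf with this last
property is \emph{almost acyclic}.

\section{Bounded sections on perfectoid spaces}

This section contains a vanishing theorem for sheaves of bounded sections. It is
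valid on any perfectoid space, and makes no use of Shimura varieties.

\subsection{Weights on an affinoid}

Let $Y=\Spa(R,R^+)$ be affinoid perfectoid. Following \cite[\S 2.2]{S15}, a subset
$\partial\subset Y$ is \emph{strongly Zariski closed} if it is the image of an
affinoid perfectoid $\Spa(S,S^+)\to Y$ for which $R\to S$ is surjective,
$R^+\to S^+$ is almost surjective, and $S^+$ is the integral closure of the image
of $R^+$. The property is preserved by pullback along maps of affinoid perfectoid
spaces \cite[Lemma 2.2.9]{S15}.

Fix such a subset, possibly empty. For a positive function $w$ on the rank one
points of $Y$, let $\cI(w)\subset\co_Y$ be the sheaf of functions $f$ that vanish
on $\partial$ and satisfy $|f(x)|\le w(x)$ at all points $x$ of rank one.

The sheaf $\cI(1)$ is almost acyclic. Indeed, it is the kernel of the map
$\co_Y^\circ\to\co_\partial^\circ$ of almost acyclic sheaves, and this map is
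almost surjective on sections over every rational subset. To treat other weights
we borrow from complex analysis the device of passing to a Hartogs domain.

\begin{lemma}\label{lem:hartogs}
Suppose $g_0,\dots,g_N\in R$ generate the unit ideal, and put $w=\max_j|g_j|$.
For every positive $\epsilon\in\Z[1/p]$ the sheaf $\cI(w^\epsil on)$ is almost
acyclic.
\end{lemma}

\begin{proof}
The function $w$ is bounded above, and bounded away from $0$. Multiplying the
$g_j$ by a common power of $p$ does not change the isomorphism class of the sheaf,
so we may assume that $w\ge1$. Consider the rational subset
\[
Z=\{\,|ug_j|\le1\text{ for all }j\,\}\subset
\Spa\big(R\langle u^{1/p^\infty}\rangle,R^+\langle u^{1/p^\infty}\rangle\big),
\]
with its projection $q:Z\to Y$. Let $\cI_Z\subset\co_Z^\circ$ be the ideal of
$q^{-1}(\partial)$. If $Y'\subset Y$ is rational then $Z'=q^{-1}(Y')$ is affinoid
perfectoid, and $\cI_Z$ is almost acyclic on it. The higher direct images of
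$\cI_Z$ are therefore almost zero, and $q_*\cI_Z$ is almost acyclic. We show that
$\cI(w^\epsilon)$ is a direct summand of $q_*\cI_Z$.

The definition of $Z$ shows that $f\mapsto fu^\epsilon$ is a map
\begin{equation}\label{inclusion}
\cI(w^\epsilon)\to q_*\cI_Z .
\end{equation}
For $m$ large, $Z$ contains the subset $|u|\le|p^m|$. Restricting to it, we may
expand any $\Phi\in\co(Z')$ as
\[
\Phi=\sum_{e\in\Z[1/p]_{\ge0}}f_eu^e,\qquad f_e\in\co(Y').
\]
The map $\Phi\mapsto f_\epsilon$ is continuous, and is compatible with shrinking
$Y'$.

If $x\in Y'$ has rank one, the Gauss norm
$\sum f_eu^e\mapsto\max_e|f_e(x)|w(x)^{-e}$ defines a point $z\in Z'$ above $x$.
The inequality
\[
|f_\epsilon(x)|\le w(x)^\epsilon\,|\Phi(z)|
\]
is clear for finite sums. These are dense in $\co(Z')$, so it holds for every
$\Phi$. Hence $\Phi\mapsto f_\epsilon$ carries $q_*\cI_Z$ into $\cI(w^\epsilon)$,
and it is a left inverse to (\ref{inclusion}).
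\end{proof}

\subsection{Lowering the weight}

Now let $Y$ be any perfectoid space, $\partial\subset Y$ a closed subset, and $L$
a line bundle generated by global sections $t_0,\dots,t_N$. Let $\epsilon$ be a
positive integer. If $L=\co_Y$ we allow any positive $\epsilon\in\Z[1/p]$, and set
$L^\epsilon=\co_Y$. Define $\cF\subset L^\epsilon$ as the sheaf of sections $f$
that vanish on $\partial$ and satisfy
\[
|f(x)|\le\max_j|t_j(x)|^\epsilon
\]
at all points of rank one. The two sides are compared using any local
trivialization of $L$.

\begin{proposition}\label{prop:lowering}
Assume there is a rational number $\delta>0$ such that each of the open subsets
\[
Y_j=\{\,|p^\delta t_l|\le|t_j|\text{ for all }l\,\}\subset Y
\]
is affinoid perfectoid, and such that $\partial\cap Y_j$ is strongly Zariski
closed in $Y_j$. Then $\cF$ is almost acyclic.
\end{proposition}

\begin{proof}
For $0\le j\le N+1$ define $\cF_j$ in the same way as $\cF$, but using the sections
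\[
p^\delta t_0,\ \dots,\ p^\delta t_{j-1},\ t_j,\ \dots,\ t_N .
\]
If we set $\eta=\delta\epsilon$, then
\[
\cF=\cF_0\supset\cF_1\supset\cdots\supset\cF_{N+1}=p^\eta\cF .
\]

Fix $j\le N$, and consider the open subset
\[
Y_j'=\bigcup_{l\neq j}\{\,|t_j|\le|p^\delta t_l|\neq0\,\}.
\]
On $Y'_j$ the term of index $j$ can be omitted from the maxima defining $\cF_j$
and $\cF_{j+1}$, and so $\cF_j/\cF_{j+1}$ vanishes there. As $Y=Y_j\cup Y_j'$, the
Mayer-Vietoris sequence gives
\[
H^i(Y,\cF_j/\cF_{j+1})=H^i(Y_j,\cF_j/\cF_{j+1}).
\]
The section $t_j$ trivializes $L$ on $Y_j$, and Lemma \ref{lem:hartogs} shows that
both $\cF_j$ and $\cF_{j+1}$ are almost acyclic on $Y_j$. The right hand side is
therefore almost zero for $i>0$. It follows that $\cF/p^\eta\cF$ is almost
acyclic, and hence that
\begin{equation}\label{divisible}
H^i(Y,\cF)/p^\eta H^i(Y,\cF)\quad\text{is almost zero for }i>0.
\end{equation}

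Every finite intersection of the $Y_j$ is a rational subset of one of them. By
Lemma \ref{lem:hartogs} again, the cohomology of $\cF$ is almost isomorphic to
that of its \v Cech complex for the cover $\{Y_j\}$. The terms of this complex are
unit balls in Banach spaces, so are $p$-adically complete.

Let $c_0$ be a \v Cech cocycle of positive degree, and let $0<\gamma<\eta$ be
rational. Using (\ref{divisible}) repeatedly, we find cochains $b_n$ and cocycles
$c_{n+1}$ with
\[
p^\gamma c_n=db_n+p^\eta c_{n+1}
\]
for all $n\ge0$. Therefore
\[
p^\gamma c_0=d\Big(\sum_{n\ge0}p^{n(\eta-\gamma)}b_n\Big).
\]
As $\gamma$ can be taken arbitrarily small, the proposition follows.
\end{proof}

\section{Good affinoids in the period domain}

We return to the map $\pi:X\to F$ of the introduction.

\subsection{Big cells}

\begin{definition}
An affinoid open $U\subset F$ is \emph{good} if $\pi^{-1}(U)$ is affinoid
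perfectoid.
\end{definition}

A rational subset of a good affinoid is good. For a positive integer $m$, define
\[
F_J(m)=\{\,|p^ms_{J'}|\le|s_J|\text{ for all }J'\,\}\subset F,
\]
where $J'$ runs over the same $2^g$ subsets as $J$.

\begin{lemma}\label{lem:cells}
Each $F_J(m)$ is a good affinoid, and the boundary is strongly Zariski closed in
its preimage.
\end{lemma}

\begin{proof}
The cell $\{s_J\neq0\}\subset\Fl$ is the space of symmetric $g\times g$ matrices,
whose entries are, up to sign, among the ratios $s_I/s_J$. In these coordinates
$\Fl_J$ is the unit polydisc. Because the $\Fl_{J'}$ cover $\Fl$, we have
\begin{equation}\label{max}
\max_I|s_I|=\max_{J'}|s_{J'}| .
\end{equation}
Hence $F_J(m)$ is a rational subset of $F\cap P$, where $P$ is the polydisc of
radius $|p|^{-2m}$. It suffices to prove both claims for $F\cap P$.

There is a diagonal matrix $\tau\in\Sp_{2g}(\Z[1/p])$, with entries $p^{\pm m}$,
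such that $\tau P=\Fl_J$. It normalizes the principal congruence subgroups away
from $p$. Conjugating the embedding $G\subset\Sp_{2g}$ by $\tau$ changes neither
$X$ nor its boundary. By the equivariance of the period map of the Siegel variety,
it replaces $\pi$ with $\tau\circ\pi$. Now apply Theorem \ref{thm:scholze} to the
conjugated embedding.
\end{proof}

The next lemma controls the points of higher rank. Given a set $\Sigma$ of
power-bounded elements in a Banach $C$-algebra $R$, denote by $R^+_\Sigma$ the
smallest open and integrally closed subring of $R$ containing $\Sigma$.

\begin{lemma}\label{lem:plus}
Let $U=\Spa(B,B^\circ)$ be good, and write $\pi^{-1}(U)=\Spa(R,R^+)$. Then
$R^+=R^+_\Sigma$, where $\Sigma$ is the image of $B^\circ$.
\end{lemma}

\begin{proof}
We must show that a continuous valuation on $R$ that is at most $1$ on $\Sigma$ is
at most $1$ on $R^+$. Such a valuation is given by a continuous map $R\to K$ to
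its completed residue field, which is perfectoid, together with an open and
bounded valuation ring $K^+\subset K$ containing the image of $B^\circ$. These
define maps
\[
x:\Spa(K,K^\circ)\to\pi^{-1}(U),\qquad y:\Spa(K,K^+)\to U
\]
such that $y$ extends $\pi\circ x$.

Each $X_{K_p}$ is proper, so the projection of $x$ to it extends uniquely to
$\Spa(K,K^+)$. By \cite[Proposition 2.4.5]{SW}, these extensions define an
extension $\tilde x:\Spa(K,K^+)\to X$ of $x$. As $F$ is separated we have
$\pi\circ\tilde x=y$, and so $\tilde x$ factors through $\pi^{-1}(U)$. Thus
$R\to K$ carries $R^+$ into $K^+$.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{prop:gluing}
Let $U=\Spa(B,B^\circ)$ be an affinoid open of $F$. Suppose there are $h\in B$ and
a rational number $\delta>0$ such that
\[
U_-=\{\,|h|\le|p|^{-\delta}\,\},\qquad U_+=\{\,|h|\ge|p|^{\delta}\,\}
\]
are both good. Then $U$ is good.
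\end{proposition}

\begin{proof}
Put $V=\pi^{-1}(U)$ and $A=\co(V)$. Let $R_-$, $R_+$, and $R_0$ be the perfectoid
algebras of functions on the preimages of $U_-$, $U_+$, and $U_-\cap U_+$.

First we show that $\co_V^\circ$ is almost acyclic. Let $w=\max\{1,|h|\}$, and
choose an integer $\kappa>0$ with $w\le|p|^{-\kappa}$. For positive
$\epsilon\in\Z[1/p]$, let $\cF^\epsilon\subset\co_V$ be the sheaf of functions
bounded by $w^\epsilon$. It is almost acyclic by Proposition \ref{prop:lowering},
applied with $\partial=\emptyset$ to the sections $1$ and $h$ of $\co_V$. The
inclusions
\[
p^{\kappa\epsilon}\cF^\epsilon\subset\co_V^\circ\subset\cF^\epsilon
\]
show that $p^{\kappa\epsilon}\mathfrak m$ kills $H^i(V,\co_V^\circ)$ for $i>0$.
Now let $\epsilon\to0$.

Next we show that $A$ is perfectoid. It is a closed subalgebra of
$R_-\times R_+$, hence a uniform Banach algebra with $A^\circ=\co^\circ(V)$. By
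the previous paragraph, the sequence
\begin{equation}\label{MV}
0\to A^\circ\to R_-^\circ\oplus R_+^\circ\to R_0^\circ\to0
\end{equation}
is almost exact. Its terms are torsion-free, so it remains almost exact modulo
$p^{1/p}$ and modulo $p$. For a perfectoid algebra $R$ the Frobenius
$R^\circ/p^{1/p}\to R^\circ/p$ is bijective. Therefore the Frobenius
$A^\circ/p^{1/p}\to A^\circ/p$ is almost bijective, and $A$ is perfectoid by
\cite[Lemma 5.6]{S12}.

Let $A^+$ be the smallest open and integrally closed subring of $A$ containing the
image of $B^\circ$. It lies in $\co^+(V)$, so there is a map
\[
\rho:V\to Y=\Spa(A,A^+).
\]
It remains to prove that $\rho$ is an isomorphism. We check this over the two
rational subsets
\[
Y_1=\{|h|\le1\},\qquad Y_2=\{|h|\ge1\}.
\]
Their preimages $V_1$ and $V_2$ lie over rational subsets $U_1\subset U_-$ and
$U_2\subset U_+$, so are affinoid perfectoid.

Let $R$ be a uniform Banach $B$-algebra, and let $\ell$ be either $T-h$ or
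$1-hT$. The norm of $R\langle T\rangle$ is the supremum of the Gauss norms attached
to the rank one valuations of $R$. These are multiplicative, and take values at
least $1$ on $\ell$. Thus multiplication by $\ell$ is injective with closed image
(compare \cite[\S 2.8]{KL}), and $R\langle T\rangle/(\ell)$ is the ring of
functions on $\{|h|\le1\}$ or $\{|h|\ge 1\}$, respectively.

The almost exactness of (\ref{MV}) allows us to lift null sequences to null
sequences, and so
\[
0\to A\langle T\rangle\to R_-\langle T\rangle\oplus R_+\langle T\rangle
\to R_0\langle T\rangle\to0
\]
is exact. As $\ell$ is not a zero divisor in the last term, the sequence stays
exact modulo $\ell$. The sheaf property on $V$ now identifies
$A\langle T\rangle/(\ell)$ with $\co(V_1)$ or $\co(V_2)$, respectively. In other
words,
\[
\rho^*:\co(Y_j)\to\co(V_j)
\]
is bijective for $j=1,2$. By the open mapping theorem it is a homeomorphism.

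Finally, $\co^+(Y_1)$ is the smallest open and integrally closed subring of
$\co(Y_1)$ containing $h$ and the image of $B^\circ$. The ring $\co^+(U_1)$ has the
same description inside $\co(U_1)$. By Lemma \ref{lem:plus}, so does $\co^+(V_1)$
inside $\co(V_1)$. Hence $\co^+(Y_1)=\co^+(V_1)$. The same argument, with $h^{-1}$
in place of $h$, shows that $\co^+(Y_2)=\co^+(V_2)$.
\end{proof}

\subsection{Small neighborhoods}

Fix an affinoid open $U=\Spa(B,B^\circ)$ of $F$. The Gerritzen-Grauert theorem
provides a cover of $U$ by good affinoids, but Proposition \ref{prop:gluing}
requires a cover with wide overlaps. For this reason, in this subsection only,
points and neighborhoods are understood in the sense of Berkovich \cite{Ber}.
Thus the points of $U$ form a compact Hausdorff space. Inclusions between affinoid
opens can be checked on these points.

The argument for the following lemma goes back to Temkin's proof \cite{Temkin} of
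the Gerritzen-Grauert theorem.

\begin{lemma}\label{lem:neighborhood}
Every point $x\in U$ has a good affinoid neighborhood in $U$.
\end{lemma}

\begin{proof}
Choose $J$ with $x\in\Fl_J$. The good affinoid $P=F_J(1)$ is a neighborhood of $x$
in $F$. Replacing $U$ by the affinoid $U\cap P$, we may assume that $U\subset P$.

Choose a surjection $C\langle T_1,\dots,T_n\rangle\to B$, and let $f_i$ be the
image of $T_i$. The completed residue field of $x$ is the same in $U$ as in $P$.
Hence there are $a_1,\dots,a_n,b\in\co(P)$ with $b(x)\neq0$ and
\[
|f_i(x)-a_i(x)/b(x)|<1
\]
for all $i$. Choose $c\in C^\times$ with $|c|<|b(x)|$, and define
\[
P'=\{\,|a_i|\le|b|\text{ for all }i,\ |c|\le|b|\,\}\subset P,
\qquad U'=U\cap P'.
\]
Then $P'$ is good. The affinoid $U'$ is a neighborhood of $x$ in $U$, because it
contains the open subset of $U$ on which $|b|>|c|$ and $|f_i-a_i/b|<1$ for all $i$.

The map
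\[
\co(P')\langle T_1,\dots,T_n\rangle\to\co(U'),\qquad T_i\mapsto f_i-a_i/b,
\]
is surjective, and the image of each $T_i$ has absolute value less than $1$ at
$x$. By definition, $x$ therefore lies in the relative interior of $U'$ over $P'$.
For an affinoid subdomain this is the topological interior
\cite[Corollary 2.5.13]{Ber}. Thus $U'$ contains a rational neighborhood $P''$ of
$x$ in $P'$. It is good, and is a neighborhood of $x$ in $U'$, hence also in $U$.
\end{proof}

Given $h_1,\dots,h_m\in B$ and a rational number $\delta>0$, attach to each
$E\subset\{1,\dots,m\}$ the rational subset
\begin{equation}\label{box}
U_E=\bigcap_{i\in E}\{\,|h_i|\ge|p|^\delta\,\}\ \cap\
\bigcap_{i\notin E}\{\,|h_i|\le|p|^{-\delta}\,\}\subset U.
\end{equation}
These are thickenings of the Laurent covers used by Tate \cite{Tate}.

\begin{lemma}\label{lem:boxes}
One can choose $h_1,\dots,h_m$ and $\delta$ so that every $U_E$ is good.
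\end{lemma}

\begin{proof}
The topology of $U$ is generated by the sets $\{|h|<a\}$ and $\{|h|>a\}$, for
$h\in B$ and $a$ real. Use Lemma \ref{lem:neighborhood}, and rescale the functions
$h$ by constants. We obtain, for each $x\in U$, finite sets
$H_x^-,H_x^+\subset B$ and a rational number $\delta_x>0$ such that
\[
N_x=\bigcap_{h\in H_x^-}\{|h|\le|p|^{-\delta_x}\}\ \cap
\bigcap_{h\in H_x^+}\{|h|\ge|p|^{\delta_x}\}
\]
lies in a good affinoid contained in $U$, and such that $x$ lies in the open set
\[
N_x'=\bigcap_{h\in H_x^-}\{|h|<|p|^{\delta_x}\}\ \cap
\bigcap_{h\in H_x^+}\{|h|>|p|^{-\delta_x}\}.
\]
Choose finitely many $x$ for which the $N'_x$ cover $U$. Let $h_1,\dots,h_m$ be
all the elements of the corresponding sets $H_x^\pm$, and let $\delta$ be the
smallest of the $\delta_x$.

A nonempty $U_E$ meets one of the chosen $N_x'$. This forces $i\notin E$ whenever
$h_i\in H_x^-$, and $i\in E$ whenever $h_i\in H_x^+$. Hence $U_E\subset N_x$, and
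so $U_E$ is a rational subset of a good affinoid.
\end{proof}

\section{The main results}

We can now prove the three theorems stated in the introduction.

\subsection{Preimages of affinoids}

\begin{proof}[Proof of Theorem \ref{thm:affinoid}]
By Lemma \ref{lem:boxes}, it suffices to show that an affinoid $U$ is good whenever
all $2^m$ subsets (\ref{box}) are good. We argue by induction on $m$, the case
$m=0$ being trivial. The induction hypothesis applies to each of the affinoids
\[
\{|h_m|\le|p|^{-\delta}\}\quad\text{and}\quad\{|h_m|\ge|p|^\delta\},
\]
with the functions $h_1,\dots,h_{m-1}$. Both are therefore good, and hence so is
$U$, by Proposition \ref{prop:gluing}.
\end{proof}

\subsection{Vanishing in positive weight}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
In case (1), the sections $t_j$ define a finite morphism $F\to\mathbb P^N$. The
subset
\[
\{\,|pt_l|\le|t_j|\text{ for all }l\,\}\subset F
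\]
is the preimage of a polydisc, so is affinoid. By Theorem \ref{thm:affinoid} it is
good. Thus Proposition \ref{prop:lowering} applies to $X$ with $\delta=1$,
$\epsilon=k$, and $\partial=\emptyset$. The resulting almost acyclic sheaf $\cF$
satisfies
\[
\mathfrak m\cF\subset(L^+)^k\subset\cF,
\]
because $L^+$ is locally generated by one of the $t_j$. This proves that
$(L^+)^k$ is almost acyclic. As $X$ is quasi-compact and quasi-separated, we may
invert $p$ to obtain $H^i(X,L^k)=0$.

In case (2), the $2^g$ sections $s_J$ generate $\omega^+$, by (\ref{max}). Lemma
\ref{lem:cells} allows us to apply Proposition \ref{prop:lowering} to them, with
$\delta=1$, $\epsilon=k$, and $\partial$ equal to the boundary. This time $\cF$ is
almost equal to $(\omega^+)^k\otimes\cI^+$.
\end{proof}

\subsection{Completed cohomology}

\begin{proof}[Proof of Theorem \ref{thm:koszul}]
Scholze's comparison theorem \cite[Theorem 4.2.1]{S15} provides an isomorphism of
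almost modules
\[
\widetilde H^i_c(\Z/p^n\Z)\otimes_{\Z_p}\co_C\cong H^i(X,\cI^+/p^n).
\]

The $\co_X^+$-module $\omega^+$ is invertible. The surjection
$\Lambda\otimes\co_X^+\to\omega^+$ therefore defines a section of
$\Lambda^\vee\otimes\omega^+$ that is locally part of a basis. Exterior
multiplication by this section gives a locally split exact sequence
\[
0\to\co_X^+\to\Lambda^\vee\otimes\omega^+\to
\textstyle\bigwedge^2\Lambda^\vee\otimes(\omega^+)^2\to\cdots\to
\bigwedge^r\Lambda^\vee\otimes(\omega^+)^r\to0 .
\]
Tensoring with $\cI^+/p^n$, we obtain a resolution of $\cI^+/p^n$.

The sheaf $(\omega^+)^k\otimes\cI^+$ is torsion-free, and for $k>0$ it is almost
acyclic by Theorem \ref{thm:vanishing}. Its reduction modulo $p^n$ is thus almost
acyclic, with global sections almost equal to $S_k/p^n$. Hence the complex of
global sections of our resolution almost computes the cohomology of $\cI^+/p^n$,
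and is almost isomorphic to $\mathcal S/p^n\mathcal S$.

For the modular curve we have $r=2$ and $\widetilde H^0_c(\Z/p^n\Z)=0$, which
gives the final claim.
\end{proof}

\end{document}
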